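\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Infinite-dimensional Banach division algebras]{Infinite-dimensional
Banach division algebras and the failure of the Gelfand--Mazur theorem
without the Jordan identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the real Hilbert space $\ell_2$, and more generally each real
space $\ell_p$ with $1<p<\infty$, carries a commutative unital bilinear
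product such that $\|x\circ y\|\le\|x\|\,\|y\|$ and multiplication by every
non-zero element is bijective. This disproves the conjecture, made by
F.~B.~Wright in 1953, that every normed division algebra is
finite-dimensional. The example satisfies all the axioms of a unital real
Jordan--Banach algebra except the Jordan identity. Over the complex field,
where complete examples cannot exist, we construct an incomplete
infinite-dimensional normed division algebra.
\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of Banach algebras survives when associativity is
weakened. A recent instance is the paper of Escolano, Peralta and Villena
\cite{EPV} on \emph{Jordan--Banach algebras}, that is, Banach spaces with a
bilinear product subject to
\begin{enumerate}[$(J1)$]
\item $\|a\circ b\|\le\|a\|\,\|b\|$;
\item $a\circ b=b\circ a$;
\item $(a^2\circ b)\circ a=(a\circ b)\circ a^2$.
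\end{enumerate}
They obtain Lie--Trotter formulae and a Gleason--Kahane--\.Zelazko theorem,
and use them to relate spectral-valued functionals to characters. The Jordan
identity $(J3)$ makes every singly generated subalgebra associative, and so
gives access to Gelfand theory. That theory rests on the Gelfand--Mazur
theorem: an associative real normed division algebra is isomorphic to $\RR$,
$\CC$ or $\mathbb H$.

Whether this foundation needs any identity at all is one of the oldest
questions on non-associative normed algebras. From now on algebras are not
assumed to be associative. A \emph{normed algebra} is an algebra with a norm
satisfying $(J1)$, and a \emph{Banach algebra} is a complete one. A non-zero
algebra is a \emph{division algebra} if the operators $L_x\colon y\mapsto xy$
and $R_x\colon y\mapsto yx$ are bijective for every $x\neq0$. Wright
\cite{Wr} conjectured a positive answer to the following question; see
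\cite[Chapter 2]{CR} for its history.

\begin{problem}\label{p Wright}
Is every normed division algebra finite-dimensional? Is this true, at least,
for real Banach division algebras?
\end{problem}

There was good evidence for the conjecture. A finite-dimensional real division
algebra has dimension $1$, $2$, $4$ or $8$ by the theorem of Bott, Milnor and
Kervaire \cite{BM,Ke}. If it is commutative, its dimension is at most $2$ by a
theorem of Hopf \cite{Ho}. Wright proved his conjecture for
\emph{absolute-valued} algebras, those with $\|xy\|=\|x\|\,\|y\|$. Urbanik and
Wright \cite{UW} showed that an absolute-valued algebra is finite-dimensional
as soon as it is unital or commutative. Kaidi, Ram\'irez and Rodr\'iguez
\cite{KRR} obtained perturbative versions of such results, for algebras with
$\|xy\|\ge c\|x\|\,\|y\|$ and $c$ close to $1$. The answer is also positive
for complex Banach algebras and for unital Jordan--Banach algebras (see
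subsection~\ref{subsec background}).

In the opposite direction, the closest results known to us are due to Cuenca
\cite{Cu} and Rodr\'iguez \cite{Ro}. They found products on
infinite-dimensional real Hilbert spaces for which all the operators $L_x$,
$x\ne0$, are bijective. Their algebras are absolute-valued, so Wright's
theorem prevents them from admitting division on the other side. To the best
of our knowledge, both questions in Problem~\ref{p Wright} have remained open.
We answer both in the negative.

\begin{theorem}\label{t main}
Let $1<p<\infty$. The real Banach space $\ell_p$, with its usual norm, admits
a bilinear product $\circ$ which has a unit, satisfies $(J1)$ and $(J2)$, and
makes $\ell_p$ a division algebra. In particular, there is a commutative
unital Banach division algebra whose underlying space is the separable
infinite-dimensional real Hilbert space.
\end{theorem}

Thus completeness, commutativity, a unit and a Hilbert norm together do not
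compensate for the loss of $(J3)$. The algebras of Theorem~\ref{t main} have
no non-zero topological divisors of zero and no non-trivial ideals.
Consequently they have no non-zero homomorphism into $\CC$.

In section~\ref{sec tower} we construct a commutative division algebra which
is the union of a chain of Euclidean spaces $A_0\subset A_1\subset\cdots$.
Multiplication by a unit vector of $A_n$ has norm $2^{O(n^2)}$ on the whole
union, and its inverse has norm $2^{O(n)}$. In section~\ref{sec completion} we
complete this algebra with respect to the weights $2^{n^3}$. Elements of the
completion are approximated so rapidly by elements of the chain that they
cannot be divisors of zero, and the Fredholm alternative then yields
Theorem~\ref{t main}. Section~\ref{sec limits} treats complex scalars, for
which the first question in Problem~\ref{p Wright} also has a negative answer
(Theorem~\ref{t complex}). We also show there that no commutative
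counterexample to the second question satisfies a uniform bound
$\|xy\|\ge c\|x\|\,\|y\|$.

\subsection{Background on normed division algebras}\label{subsec background}

We first recall why the two positive cases mentioned above hold
(cf.\ \cite[Chapter 2]{CR}). In a Banach division algebra, $L_x^{-1}$ is
bounded for each $x\ne0$ by the open mapping theorem. If the scalars are
complex and $b\ne0$, choose $\zeta$ in the spectrum of $L_b^{-1}L_a$. Then
$L_{a-\zeta b}$ is not invertible, so $a=\zeta b$, and the algebra is
one-dimensional.

Suppose instead that a unital real Jordan--Banach algebra is a division
algebra in the above sense. The subalgebra generated by $\unit$ and one
further element is associative and commutative, and has no non-zero
topological divisors of zero. By a theorem of Kaplansky \cite{Ka49} it is
$\RR$ or $\CC$. Since $i^2=j^2=-\unit$ implies $(i-j)\circ(i+j)=0$, the whole
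algebra is $\RR$ or $\CC$.

A \emph{Euclidean space} is a finite-dimensional real inner product space. Its
norm is written $|\cdot|$. Direct sums of Euclidean spaces are orthogonal, and
tensor products carry the usual inner product. For every Euclidean space $E$
there are a non-zero Euclidean space $S$ and a linear map $x\mapsto\gamma_x$
from $E$ to the operators on $S$ such that
\begin{equation}\label{eq Clifford}
|\gamma_xs|=|x|\,|s|\qquad(x\in E,\ s\in S).
\end{equation}
One may take for $S$ the exterior algebra of $E$, and for $\gamma_x$ the sum
of exterior multiplication by $x$ and its adjoint. This is the classical
Clifford representation, whose infinite-dimensional form underlies the
one-sided examples of \cite{Cu,Ro}. On a tensor product $Y\otimes S$ we
abbreviate $I\otimes\gamma_x$ to $\gamma_x$, and $B\otimes I$ to $B$ when $B$
is an operator defined on $Y$.

We also use a theorem of Pe{\l}czy\'nski \cite{Pe}: for $1<p<\infty$, the
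$\ell_p$-sum of any sequence of non-zero Euclidean spaces is isomorphic to
$\ell_p$. It is needed only when $p\ne2$.

\section{A division algebra of countable dimension}\label{sec tower}

Topology forbids a large Euclidean space to act invertibly on itself, but by
\eqref{eq Clifford} it can act invertibly on a larger space. We shall
therefore alternate two operations. The first defines the missing products
without creating divisors of zero. The second enlarges the space so that the
resulting injective operators become bijective. For the latter we use the
familiar augmented matrix of a least squares problem, with a Clifford operator
in place of the identity block. This keeps the matrix linear in $x$.

\begin{lemma}\label{l dilation}
Let $Y,Z,S$ be Euclidean spaces, let $\gamma$ be an orthogonal operator on
$S$, and let $B\colon Y\to Z$ be a linear map with $|By|\ge r|y|$ for all $y$,
where $r>0$. For $y\in Y\otimes S$ and $z\in Z\otimes S$ put
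\[
f=By+r\gamma z,\qquad g=B^*z.
\]
Then $|(f,g)|\ge\frac r2\,|(y,z)|$.
\end{lemma}

\begin{proof}
Write $z=z_1+z_2$ with $z_1\in B(Y)\otimes S$ and
$z_2\in(\ker B^*)\otimes S$. These two subspaces are orthogonal and invariant
under $\gamma$. The operator $B^*$ is bounded below by $r$ on the first one,
so $r|z_1|\le|g|$. The components of $f$ in the two subspaces are
$By+r\gamma z_1$ and $r\gamma z_2$. Hence $r|z_2|\le|f|$ and
\[
r|y|\le|By|\le|f|+r|z_1|\le|f|+|g|.
\]
Adding the squares gives $r^2(|y|^2+|z|^2)\le3(|f|^2+|g|^2)$.
\end{proof}

For the rest of the paper we fix
\[
\rho_n=2^{-5n},\qquad K_n=2^{5n^2+n}\qquad(n\ge0).
\]
Thus $\rho_n\le1\le K_n$, $\rho_{n+1}=\rho_n/32$ and
$K_{n+1}=64K_n/\rho_n^2$.

\begin{theorem}\label{t tower}
There are Euclidean spaces
$\{0\}=A_{-1}\subsetneq A_0\subsetneq A_1\subsetneq\cdots$, with isometric
inclusions, and a commutative bilinear product on $A_\infty=\bigcup_nA_n$ such
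that
\begin{equation}\label{eq filtration}
A_{n-1}A_n\subseteq A_n\qquad(n\ge0)
\end{equation}
and
\begin{equation}\label{eq two-sided}
\tfrac12\rho_{m+1}|a|\,|y|\le|ay|\le2K_{m+1}|a|\,|y|
\qquad(m\ge0,\ a\in A_m,\ y\in A_\infty).
\end{equation}
\end{theorem}

\begin{proof}
Write $M_n$ for the orthogonal complement of $A_{n-1}$ in $A_n$. We construct
by induction the space $A_n$ and a bilinear map $A_{n-1}\times A_n\to A_n$.
This map will be symmetric on $A_{n-1}\times A_{n-1}$, will extend the map of
the previous stage, and will satisfy
\begin{gather}
\rho_n|a|\,|y|\le|ay|\le K_n|a|\,|y|,\label{eq ind1}\\
|ab+a\eta+b\xi|\ge\rho_n|a|\,|b|-|a|\,|\eta|-|b|\,|\xi|\label{eq ind2}
\end{gather}
for all $a,b\in A_{n-1}$, $y\in A_n$ and $\xi,\eta\in M_n$.

For $n=0$ take $A_0=\RR$. Both conditions are trivial because $A_{-1}=\{0\}$.
Suppose that stage $n$ has been reached, and put $\rho=\rho_n$, $K=K_n$ and
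$r=\rho/16=2\rho_{n+1}$.

\smallskip
\emph{Step 1: a product on $A_n\times A_n$ without divisors of zero.}
Let $W=M_n\otimes M_n$. Given $x,y\in A_n$, write $x=a+\xi$ and $y=b+\eta$
with $a,b\in A_{n-1}$ and $\xi,\eta\in M_n$. Define
\[
P_xy=ab+a\eta+b\xi\in A_n,\qquad
Q_xy=\frac K\rho\,(\xi\otimes\eta+\eta\otimes\xi)\in W,
\]
and let $B_xy=(P_xy,Q_xy)\in A_n\oplus W$. These expressions are bilinear and
symmetric in $(x,y)$. Since $P_xy=ay+b\xi$ and
\[
|\xi\otimes\eta+\eta\otimes\xi|^2=2|\xi|^2|\eta|^2+2\langle\xi,\eta\rangle^2,
\]
we have
\begin{equation}\label{eq PQ}
\|P_x\|\le2K|x|,\qquad\|Q_x\|\le\frac{2K}\rho|x|,\qquad
|Q_xy|\ge\frac K\rho|\xi|\,|\eta|.
\end{equation}
We claim that
\begin{equation}\label{eq B}
|B_xy|\ge r|x|\,|y|\qquad(x,y\in A_n).
\end{equation}
We may assume that $|x|=|y|=1$ and, by symmetry, that $|\xi|\le|\eta|$.
\begin{enumerate}[$(a)$]
\item If $|\eta|\le\rho/4$, then $|a|\,|b|\ge15/16$, and \eqref{eq ind2} gives
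$|P_xy|\ge\frac{15}{16}\rho-\frac12\rho\ge r$.
\item If $|\xi|\le\rho/(4K)$, then $|a|\ge3/4$, and \eqref{eq ind1} gives
$|P_xy|\ge|ay|-|b\xi|\ge\frac34\rho-\frac14\rho\ge r$.
\item In the remaining case, \eqref{eq PQ} gives
$|Q_xy|\ge\frac K\rho\cdot\frac\rho{4K}\cdot\frac\rho4=r$.
\end{enumerate}
This proves \eqref{eq B}.

\smallskip
\emph{Step 2: the space $A_{n+1}$.}
Choose $S$ and $\gamma$ as in \eqref{eq Clifford} for $E=A_n$, and fix a unit
vector $s_0\in S$. Set
\[
A_{n+1}=(A_n\otimes S)\oplus(A_n\otimes S)\oplus(W\otimes S),
\]
and identify $y\in A_n$ with $(y\otimes s_0,0,0)$. For $x\in A_n$ and
$(u,v,w)\in A_{n+1}$ define
\begin{equation}\label{eq product}
x\,(u,v,w)=\bigl(P_xu+r\gamma_xv,\ \ P_x^*v+r^{-1}Q_x^*w,\ \
Q_xu+\gamma_xw\bigr).
\end{equation}
This is a bilinear map $A_n\times A_{n+1}\to A_{n+1}$. For $x,y\in A_n$ it
gives
\begin{equation}\label{eq restriction}
xy=\bigl((P_xy)\otimes s_0,\ 0,\ (Q_xy)\otimes s_0\bigr),
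\end{equation}
so it is symmetric on $A_n\times A_n$. If $x\in A_{n-1}$, then $Q_x=0$ and
$P_xy$ is the product of stage $n$. Hence the new map extends the old one.

\smallskip
\emph{Step 3: the estimates at stage $n+1$.}
Let $x\in A_n$ with $|x|=1$. Apply Lemma~\ref{l dilation} with $Y=A_n$,
$Z=A_n\oplus W$, $B=B_x$, $\gamma=\gamma_x$, $y=u$ and $z=(v,r^{-1}w)$. Then
$f$ consists of the first and third coordinates in \eqref{eq product}, and $g$
is the second. Since $r\le1$, we obtain
\[
|x\,(u,v,w)|\ge\frac r2\,|(u,v,r^{-1}w)|\ge\rho_{n+1}|(u,v,w)|.
\]
The operator \eqref{eq product} is the sum of
$P_x\oplus P_x^*\oplus\gamma_x$ and the map
\[
(u,v,w)\mapsto(r\gamma_xv,\ r^{-1}Q_x^*w,\ Q_xu).
\]
By \eqref{eq PQ}, its norm is at most $2K+32K/\rho^2\le K_{n+1}$. Thus
\eqref{eq ind1} holds at stage $n+1$.

Next let $a,b\in A_n$ and $\xi,\eta\in M_{n+1}$. Let $\Pi$ be the orthogonal
projection of $A_{n+1}$ onto
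$(A_n\otimes s_0)\oplus\{0\}\oplus(W\otimes s_0)$. By \eqref{eq restriction}
and \eqref{eq B},
\[
|\Pi(ab)|=|B_ab|\ge r|a|\,|b|.
\]
Write $\eta=(u,v,w)$. As $\eta\perp A_n$, we have
$u\in A_n\otimes s_0^\perp$. Therefore $P_au\in A_n\otimes s_0^\perp$ and
$Q_au\in W\otimes s_0^\perp$, whence
\[
|\Pi(a\eta)|=|\Pi(r\gamma_av,0,\gamma_aw)|\le|a|\,|\eta|.
\]
In the same way $|\Pi(b\xi)|\le|b|\,|\xi|$. These three inequalities give
\eqref{eq ind2} at stage $n+1$.

The induction is complete. The maps so obtained define a commutative product
on $A_\infty$ which satisfies \eqref{eq filtration}.

\smallskip
\emph{Step 4: proof of \eqref{eq two-sided}.}
Fix $a\in A_m$ with $|a|=1$. For $n\ge m+1$ let $T_n\colon A_n\to A_n$ be
multiplication by $a$. Since $a\in A_{n-1}$, in \eqref{eq product} we have
$P_a=T_n$ and $Q_a=0$. Hence $T_{n+1}$ differs from
\[
(T_n\otimes I)\oplus(T_n^*\otimes I)\oplus(I\otimes\gamma_a)
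\]
by an operator of norm $2\rho_{n+1}$. The operators $T_n$ and $T_n^*$ have the
same singular values, and $\gamma_a$ is orthogonal. So, if the singular values
of $T_n$ lie in an interval $[\alpha,\beta]$ containing $1$, those of
$T_{n+1}$ lie in $[\alpha-2\rho_{n+1},\beta+2\rho_{n+1}]$. By
\eqref{eq ind1}, the singular values of $T_{m+1}$ lie in
$[\rho_{m+1},K_{m+1}]$. Since
\[
\sum_{n\ge m+1}2\rho_{n+1}=\tfrac2{31}\rho_{m+1},
\]
the singular values of every $T_n$ lie in $[\frac12\rho_{m+1},2K_{m+1}]$.
\end{proof}

\begin{remark}
The purpose of \eqref{eq ind2} is to control the growth of $K_n$. If only
\eqref{eq ind1} were used in Step 1, the coefficient of $Q_x$ would be of
order $K^2/\rho$, and $K_n$ would be squared at each stage. The next section
needs weights $\lambda_n$ for which both $K_{n+1}/\lambda_n$ and
$K_{n+1}\lambda_{n+1}/\lambda_n^2$ are summable, and this requires slower
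growth.
\end{remark}

\section{Completion and the failure of the Gelfand--Mazur theorem}
\label{sec completion}

We keep the spaces $A_n$ and $M_n$ of Theorem~\ref{t tower}. Fix
$1<p<\infty$ and put $\lambda_n=2^{n^3}$. Let $\fA$ be the Banach space of all
sequences $x=(x_n)_{n\ge0}$ with $x_n\in M_n$ and
\[
\|x\|=\Bigl(\sum_{n\ge0}\lambda_n^p|x_n|^p\Bigr)^{1/p}<\infty .
\]
We identify $A_\infty$ with the dense subspace of finitely supported
sequences, and write
\[
\pi_nx=x_n,\qquad x_{\le n}=x_0+\dots+x_n,\qquad x_{>n}=x-x_{\le n}.
\]
Since $|x_n|\le\|x\|/\lambda_n$, the Euclidean norm
$|x|=(\sum_n|x_n|^2)^{1/2}$ is a continuous norm on $\fA$. Since
$\lambda_0+\dots+\lambda_n\le2\lambda_n$, we also have
\begin{equation}\label{eq comparison}
\|z\|\le2\lambda_n|z|\qquad(z\in A_n).
\end{equation}

Put $c_n=2K_{n+1}$. As $c_n=2^{O(n^2)}$, the three series
\begin{equation}\label{eq series}
\sum_{n\ge0}\frac{c_n}{\lambda_n},\qquad
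\sum_{n\ge1}\frac{\lambda_{n-1}}{\lambda_n},\qquad
\sum_{n\ge0}\frac{c_n\lambda_{n+1}}{\lambda_n^2}
\end{equation}
converge. Moreover, the tails $\varepsilon_m=\sum_{n>m}c_n/\lambda_n$
($m\ge-1$) satisfy
\begin{equation}\label{eq tails}
\lim_{m\to\infty}\varepsilon_m/\rho_{m+1}=0.
\end{equation}
The letter $C$ will denote absolute constants.

We begin with the continuity of the product. We split $xy$ according to which
factor has the higher index, as in Bony's paraproduct decomposition
\cite{Bo}. By \eqref{eq filtration}, a product can leave the level of its
higher factor only when both factors lie on the same level. In that case two
weights $\lambda_n$ are available to absorb one weight $\lambda_{n+1}$.

\begin{lemma}\label{l bounded}
The product of $A_\infty$ extends to a bounded commutative product on $\fA$.
For $a,b\in M_i$, and for $y\in\fA$ with $y_{\le i}=0$, we have
\begin{equation}\label{eq pieces}
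\|ay\|\le C\frac{c_i}{\lambda_i}\|a\|\,\|y\|,\qquad
\|ab\|\le2\frac{c_i\lambda_{i+1}}{\lambda_i^2}\|a\|\,\|b\|.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $y\in A_\infty$ and $y_{\le i}=0$. For $j>i$,
Theorem~\ref{t tower} gives $ay_j\in A_j$ and $|ay_j|\le c_i|a|\,|y_j|$. Write
\[
ay=\sum_{j>i}\pi_j(ay_j)+\sum_{j>i}(I-\pi_j)(ay_j).
\]
The first sum has norm at most $c_i|a|\,\|y\|$. The $j$th term of the second
sum lies in $A_{j-1}$. By \eqref{eq comparison}, its norm is at most
\[
2\lambda_{j-1}c_i|a|\,|y_j|\le2\frac{\lambda_{j-1}}{\lambda_j}c_i|a|\,\|y\|.
\]
Since $|a|=\|a\|/\lambda_i$, the first inequality in \eqref{eq pieces} follows
for such $y$. The second follows from $ab\in A_{i+1}$, from
$|ab|\le c_i|a|\,|b|$ and from \eqref{eq comparison}.

For arbitrary $x,y\in A_\infty$, commutativity gives
\[
xy=\sum_ix_i\,y_{>i}+\sum_iy_i\,x_{>i}+\sum_ix_iy_i.
\]
By \eqref{eq pieces} and \eqref{eq series}, $\|xy\|\le C\|x\|\,\|y\|$. The
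product and the estimates now extend to $\fA$ by density.
\end{proof}

The next lemma shows that completion creates no divisors of zero. Its lower
bound is in the weaker norm $|\cdot|$.

\begin{lemma}\label{l injective}
For each non-zero $x\in\fA$ there are $m\ge0$ and $\delta>0$ such that
\[
|xy|\ge\delta|y|\quad\text{and}\quad|x_{\le k}\,y|\ge\delta|y|
\qquad(y\in\fA,\ k\ge m).
\]
\end{lemma}

\begin{proof}
By continuity, \eqref{eq two-sided} holds for all $y\in\fA$. In particular,
\begin{equation}\label{eq one level}
|x_ny|\le\frac{c_n}{\lambda_n}\|x\|\,|y|\qquad(n\ge0,\ y\in\fA).
\end{equation}
Since $|x_{\le m}|\to|x|>0$, by \eqref{eq tails} we can choose $m$ such that
\[
\delta:=\tfrac12\rho_{m+1}|x_{\le m}|-\varepsilon_m\|x\|>0.
\]
For $k\ge m$, the estimates \eqref{eq two-sided} and \eqref{eq one level} give
\[
|x_{\le k}\,y|\ge|x_{\le m}\,y|-\sum_{m<n\le k}|x_ny|\ge\delta|y|.
\]
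Letting $k\to\infty$ we obtain $|xy|\ge\delta|y|$.
\end{proof}

\begin{theorem}\label{t division}
For each non-zero $x\in\fA$, the operator $L_x\colon\fA\to\fA$ is bijective.
\end{theorem}

\begin{proof}
By Lemma~\ref{l injective}, $L_x$ is injective. In view of the Fredholm
alternative, it suffices to show that $L_x$ is a compact perturbation of an
invertible operator on $\fA$.

Take $m$ and $\delta$ from Lemma~\ref{l injective}. For $j\ge m+2$ put
$a_j=x_{\le j-2}$, and define
\[
D_j\colon M_j\to M_j,\qquad D_j\eta=\pi_j(a_j\eta).
\]
By \eqref{eq one level},
\begin{equation}\label{eq D upper}
|D_j\eta|\le|a_j\eta|\le\varepsilon_{-1}\|x\|\,|\eta|.
\end{equation}
Multiplication by $a_j$ is injective. By \eqref{eq filtration} it leaves
invariant the finite-dimensional spaces $A_{j-1}$ and $A_j$, so it maps each
of them onto itself. Given $\eta\in M_j$, the vector $a_j\eta-D_j\eta$ lies in
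$A_{j-1}$, and therefore equals $a_jb$ for some $b\in A_{j-1}$. As
$b\perp\eta$,
\begin{equation}\label{eq D lower}
|D_j\eta|=|a_j(\eta-b)|\ge\delta|\eta-b|\ge\delta|\eta|.
\end{equation}
For $j<m+2$ let $D_j$ be the identity of $M_j$. By \eqref{eq D upper} and
\eqref{eq D lower}, each $D_j$ is invertible, and the norms of $D_j$ and
$D_j^{-1}$ are bounded independently of $j$. Hence $D=\bigoplus_jD_j$ is a
bounded invertible operator on $\fA$.

For $j\ge m+2$ and $\eta\in M_j$ we have
\[
(L_x-D)\eta=(I-\pi_j)(a_j\eta)+x_{j-1}\eta+x_j\eta+\eta\,x_{>j}.
\]
The first term lies in $A_{j-1}$, and we estimate it by \eqref{eq comparison}
and \eqref{eq D upper}. The other three terms are estimated by
\eqref{eq pieces}. The result is
\[
\|(L_x-D)\pi_j\|\le C\|x\|\Bigl(\frac{\lambda_{j-1}}{\lambda_j}
+\frac{c_{j-1}}{\lambda_{j-1}}+\frac{c_j\lambda_{j+1}}{\lambda_j^2}
+\frac{c_j}{\lambda_j}\Bigr).
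\]
By \eqref{eq series}, the series of finite-rank operators
$\sum_j(L_x-D)\pi_j$ converges in operator norm. Its sum agrees with $L_x-D$
on the dense subspace $A_\infty$. Thus $L_x-D$ is compact.
\end{proof}

It remains to provide a unit. We do so by the standard isotopy known as
Kaplansky's trick \cite{Ka53}.

\begin{proof}[Proof of Theorem~\ref{t main}]
Fix a non-zero $e\in\fA$. By Theorem~\ref{t division}, $L_e$ has a bounded
inverse. Define
\[
x\circ y=(L_e^{-1}x)(L_e^{-1}y)\qquad(x,y\in\fA).
\]
This product is bounded and commutative. The element $ee$ is its unit, because
$(ee)\circ y=e\,(L_e^{-1}y)=y$. For $x\ne0$, the map $y\mapsto x\circ y$ is
the composition of the bijections $L_e^{-1}$ and $L_{L_e^{-1}x}$.

The space $\fA$ is isometric to an $\ell_p$-sum of non-zero Euclidean spaces.
It is therefore isomorphic to $\ell_p$, and we transport $\circ$ along an
isomorphism. Multiplying the product by a sufficiently small positive constant
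gives $(J1)$. This preserves commutativity, the division property and the
existence of a unit.
\end{proof}

\begin{remark}
The Lie--Trotter formulae of \cite{EPV} behave differently from the
Gelfand--Mazur theorem: along powers of two they need no identity. Consider
any unital Banach algebra. Passing to the equivalent algebra norm
$\inf_t\{|t|+\|x-t\unit\|\}$, we may assume that $\|\unit\|=1$. Let $x^{[k]}$
be the result of squaring $x$ a total of $k$ times. From
$x^2-y^2=x(x-y)+(x-y)y$ we get
\[
\|x^{[k]}-y^{[k]}\|\le2^kR^{2^k}\|x-y\|
\qquad(R\ge1,\ \|x\|\le R,\ \|y\|\le R).
\]
Consequently $E_k=(\unit+2^{-k}a)^{[k]}$ satisfies
$\|E_{k+1}-E_k\|\le2^{-k-2}\|a\|^2e^{\|a\|}$. So $E_k$ converges to an element
$e^a$, and $e^a=\unit+a+O(\|a\|^2)$ as $a\to0$. As a formal series, this is
the exponential of Drensky and Gerritzen \cite{DG}. The same inequality shows
that $f(2^{-k})^{[k]}\to e^a$ whenever $f(t)=\unit+ta+o(t)$. For example,
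$(e^{a/2^k}e^{b/2^k})^{[k]}\to e^{a+b}$ holds in the algebras of
Theorem~\ref{t main}.
\end{remark}

\section{Complex scalars and uniform lower bounds}\label{sec limits}

We saw in subsection~\ref{subsec background} that Theorem~\ref{t main} has no
complex analogue. For associative complex algebras, the Gelfand--Mazur theorem
holds without completeness. In general completeness is indispensable, as a
free construction shows.

\begin{theorem}\label{t complex}
There is an infinite-dimensional commutative complex normed division algebra.
\end{theorem}

\begin{proof}
For a set $I$, let $\CC^{(I)}$ be the vector space with basis
$(e_i)_{i\in I}$, equipped with the $\ell_1$-norm. By a \emph{partial algebra}
we mean a pair of sets $I\subseteq J$ together with a symmetric bilinear map
$\CC^{(I)}\times\CC^{(I)}\to\CC^{(J)}$ such that $\|e_ie_j\|_1\le1$ for all
$i,j\in I$, and $uv\ne0$ whenever $u,v\ne0$. The union of a chain of partial
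algebras, each extending the previous ones, is a partial algebra. We use two
kinds of extension.

\emph{Adding products.} For each unordered pair $\{j,k\}\subseteq J$ not
contained in $I$, with $j=k$ allowed, let $e_je_k$ be a new basis vector. This
extends the product to $\CC^{(J)}\times\CC^{(J)}$. Suppose that $uv=0$ with
$u,v\ne0$, and regard $u,v$ as linear polynomials in the indeterminates $e_j$.
The coefficients of the new basis vectors in $uv$ vanish. Hence the polynomial
product of $u$ and $v$ involves no indeterminate indexed by $J\setminus I$,
and so neither does $u$ or $v$. This contradicts the absence of divisors of
zero in $\CC^{(I)}$. Thus the extension is a partial algebra.

\emph{Adding a quotient.} Let $x=\sum_jx_je_j\in\CC^{(I)}$ be non-zero, and
let $y\in\CC^{(J)}\setminus x\,\CC^{(I)}$. Choose $i$ with $x_i\ne0$. Adjoin a
new basis vector $g$ to both spaces. Adjoin further basis vectors $h$ and
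$f_j$ ($j\in I\setminus\{i\}$) to the target space. Define
\[
gg=h,\qquad e_jg=\varepsilon f_j\quad(j\ne i),\qquad
e_ig=\frac\varepsilon{x_i}\Bigl(y-\sum_{j\ne i}x_jf_j\Bigr),
\]
where $\varepsilon>0$ is so small that these vectors have norm at most $1$.
Then $x(g/\varepsilon)=y$.

Suppose that $(a+\alpha g)(b+\beta g)=0$, where $a,b\in\CC^{(I)}$ and both
factors are non-zero. The coefficient of $h$ gives $\alpha\beta=0$, say
$\alpha=0$. Then $a\ne0$, and $\beta\ne0$ because the old product has no
divisors of zero. The coefficients of the $f_j$ show that $a$ is a multiple of
$x$. Hence $xb+\beta\varepsilon y=0$, contrary to the choice of $y$. So this
extension is also a partial algebra.

Start with $I=\{0\}$, $J=\{0,1\}$ and $e_0e_0=e_1$. Given a partial algebra,
well-order its pairs $(x,y)\in\CC^{(I)}\times\CC^{(J)}$ with $x\ne0$. Run
through them by transfinite recursion, adding a quotient whenever $xz=y$ has
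no solution yet, and taking unions at limit stages. Then add products. Repeat
this whole procedure countably many times and take the union.

The product is now everywhere defined, and it satisfies
$\|uv\|_1\le\|u\|_1\|v\|_1$. It has no divisors of zero, and every equation
$xz=y$ with $x\ne0$ is solvable. Each round adds new basis vectors, so the
dimension is infinite.
\end{proof}

In the algebras of Theorem~\ref{t main}, each $x\ne0$ admits a constant
$c(x)>0$ such that $\|x\circ y\|\ge c(x)\|x\|\,\|y\|$ for all $y$. This
constant cannot be chosen independently of $x$. Indeed, with a uniform
constant Hopf's finite-dimensional argument \cite{Ho} goes through.

\begin{proposition}\label{p Hopf}
Let $A$ be a commutative real Banach division algebra. If there is $c>0$ such
that $\|xy\|\ge c\|x\|\,\|y\|$ for all $x,y\in A$, then $\dim A\le2$.
\end{proposition}

\begin{proof}
Let $\Omega=A\setminus\{0\}$, and define $q\colon\Omega\to\Omega$ by
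$q(x)=x^2$. The derivative $2L_x$ is invertible at each point, so $q$ is open.
Since $x^2-y^2=(x-y)(x+y)$, we have $q(x)=q(y)$ exactly when $x=\pm y$.

Suppose that $x_k^2\to z\in\Omega$. Then
$\|x_k-x_l\|\,\|x_k+x_l\|\to0$ as $k,l\to\infty$. The larger of these two
factors is at least $\|x_k\|\ge\|x_k^2\|^{1/2}$, so the smaller tends to $0$.
After passing to a subsequence and changing signs, $(x_k)$ is a Cauchy
sequence. Therefore $z\in q(\Omega)$, and $q(\Omega)$ is closed in $\Omega$.

If $\dim A\ge3$, then $\Omega$ is connected and simply connected. Hence $q$
induces a homeomorphism of $\Omega/\{\pm1\}$ onto $\Omega$. This is
impossible, since the fundamental group of $\Omega/\{\pm1\}$ has order two.
\end{proof}

We do not know whether an infinite-dimensional non-commutative real Banach
division algebra can satisfy a uniform bound $\|xy\|\ge c\|x\|\,\|y\|$, or
whether the algebra in Theorem~\ref{t complex} can be chosen to have a unit.

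\end{document}
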